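\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[left=2cm,right=2cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cyc}{cyc}

\title[]{The logarithmic law for random determinants with a variance profile with applications to permanent estimators}
\author{Claude}
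\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish a logarithmic law, with an error bounded in probability, for determinants of matrices with independent centered entries, bounded fourth moments and a broadly connected variance profile. It implies a conjecture of Costello and Vu and gives the exact accuracy of the Godsil--Gutman and Barvinok permanent estimators on dense bipartite graphs.
\end{abstract}
\maketitle

\section{Introduction}

The size of the determinant of an $n\times n$ matrix $A$ with independent centered entries of variance one is known very precisely. Following the work of Girko \cite{Gi}, Nguyen and Vu \cite{NV} and Bao, Pan and Zhou \cite{BPZ} proved the \emph{logarithmic law}
\begin{equation}\label{eq:classical}
 \frac{\ln (\det A)^2-\ln (n-1)!}{\sqrt{2\ln n}}\to \mathcal N(0,1)\quad\textrm{in distribution},
\end{equation}
in \cite{BPZ} under just a uniform bound on the fourth moments.

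Much less is known if the entries have different variances $s_{ij}$. The interest in this case comes from the identity $\E(\det A)^2=\per S$, where $S=(s_{ij})$, which makes $(\det A)^2$ an unbiased and easily computable estimator of the permanent. It was introduced by Godsil and Gutman \cite{GG} with random signs and by Barvinok \cite{Ba99} with Gaussian variables. Barvinok showed that for every $S$ the ratio of his estimator to the permanent is with high probability at most exponentially small. For variances lying between two positive constants, Friedland, Rider and Zeitouni \cite{FRZ} improved the approximation factor to $e^{o(n)}$, and Costello and Vu \cite{CV} to $\exp(O(n^{2/3}\ln n))$, for both estimators. The main conjecture of \cite{CV} asserts that for such variances, with probability $1-o(1)$,
\begin{equation}\label{eq:CV}
 (\det A)^2=n^{O(1)}\,\E(\det A)^2,\qquad |\det A|=n^{O(1)}\,\E|\det A|.
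\end{equation}
Later Rudelson and Zeitouni \cite{RZ} obtained the factor $\exp(\sqrt n(\ln n)^{O(1)})$ for Gaussian entries and the much larger class of \emph{broadly connected} profiles, in which most of the variances may vanish. Related results include the exponential asymptotics of expected determinants in \cite{BBM} and local laws for inhomogeneous matrices, such as \cite{AEK}. The errors in such local laws are of order $n^\varepsilon$, whereas \eqref{eq:CV} requires control of $\ln|\det A|$ on the scale $\ln n$. To the best of our knowledge the conjecture has remained open.

Our aim is to show that for every broadly connected profile and entries with bounded fourth moments,
\begin{equation}\label{eq:intro}
 \ln(\det A)^2=\ln\per S-\ln n+\sqrt{2\ln n}\,g+O_{\p}(1),
\end{equation}
where $g$ is a standard Gaussian variable. Thus \eqref{eq:classical} remains true once $n!$ is replaced by $\per S$. In particular \eqref{eq:CV} holds, and the first exponent is $-1+o(1)$ whatever the profile. Some assumption beyond the variances is necessary, and we show that \eqref{eq:CV} fails if only a moment of order $p<4$ is bounded.

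The proof is based on an idea from Adamczak's work on neural networks with independent layers \cite[proof of Theorem 3.10]{Ad}. There the layers are exposed one at a time, and the crucial observation is that a layer whose Lipschitz constant is large for frozen weights has a bounded one after the weights are integrated out. We treat the rows of $A$ as layers. For frozen remaining rows, $(\det A)^2$ is a quadratic form of rank one in a given row, and its relative fluctuations are of constant order. We prove that after $r-1$ other rows are integrated out, the form, normalized to have trace one, has operator norm of order $1/r$, and in fact $(1+o(1))/r$ for $r=o(n)$. The logarithm in \eqref{eq:intro} is the sum of these norms.

\medskip
Section \ref{sec:notation} introduces the assumptions together with examples. Section \ref{sec:results} contains the main theorem, its applications and a discussion of its hypotheses. We prove the theorem in Section \ref{sec:proofs} and the corollaries in Section \ref{sec:applications-proofs}. Proofs of auxiliary lemmas of a standard nature are collected in the Appendix.

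\section{Notation and setting}\label{sec:notation}

\subsection{Preliminary notation}
We write $[n]=\{1,\ldots,n\}$, $\|\cdot\|_2$ for the Euclidean norm and $\|\cdot\|_{op}$ for the operator norm. Inequalities between symmetric matrices refer to the positive semidefinite order. The permanent is $\per S=\sum_\pi\prod_i s_{i\pi(i)}$, with the sum over all permutations of $[n]$. A vector is $m$-\emph{sparse} if it has at most $m$ nonzero coordinates. We set $\ln 0=-\infty$.

The letters $C,c$ denote positive constants which may change between occurrences. Unless stated otherwise they depend only on the parameters $\delta,\mu$ introduced below. The same applies to the $O(\cdot)$ notation and to the phrase ``for large $n$''.

\subsection{Main setting}
Let $S=(s_{ij})_{i,j\le n}$ be a deterministic matrix and let
\[
 A=(\sqrt{s_{ij}}\,\xi_{ij})_{i,j\le n}.
\]
We denote the rows of $A$ by $x_1,\ldots,x_n$ and put $\xi_i=(\xi_{ij})_{j\le n}$ and $\Sigma_i=\mathrm{diag}(s_{i1},\ldots,s_{in})$, so that $x_i=\Sigma_i^{1/2}\xi_i$. Fix $\delta\in(0,1/2)$ and $\mu\ge3$. We call a row $i$ and a column $j$ \emph{neighbours} if $s_{ij}\ge\delta$.

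\medskip
\textbf{Assumption A}
\begin{enumerate}
 \item The $\xi_{ij}$ are independent real random variables with $\E\xi_{ij}=0$, $\E\xi_{ij}^2=1$, $\E\xi_{ij}^4\le\mu$.
 \item For all $i,j$, $0\le s_{ij}\le1$.
 \item Every row and every column has at least $\delta n$ neighbours.
 \item For every set $J$ of columns, the set $N(J)$ of rows with at least $\lfloor\delta|J|\rfloor$ neighbours in $J$ satisfies $|N(J)|\ge\min((1+\delta)|J|,n)$.
\end{enumerate}
\medskip

Items (3) and (4) are the broad connectivity condition of \cite{RZ}, written with a single parameter. Expanding the determinant and using (1) gives $\E(\det A)^2=\per S$.

\subsection*{Examples}

\subsubsection*{Flat profiles}
If $\delta\le s_{ij}\le1$ for all $i,j$, then (2)--(4) hold. After multiplying $A$ by a scalar, this is the setting of the conjecture \eqref{eq:CV}.

\subsubsection*{Dense bipartite graphs}
Let $S$ be the $0$--$1$ matrix of a bipartite graph with minimum degree at least $(1/2+\eta)n$, so that $\per S$ is the number of its perfect matchings. Then (2)--(4) hold with $\delta=\eta/2$. Indeed, if $|J|\ge(1-\eta)n/2$, then every row has at least $\eta n/2$ neighbours in $J$. For smaller nonempty $J$, counting edges gives $(1/2+\eta)n|J|\le|N(J)||J|+\delta|J|n$, and so $|N(J)|\ge n/2\ge(1+\delta)|J|$.

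\subsubsection*{Rescaled profiles}
The ratio $(\det A)^2/\per S$ does not change when rows and columns of $S$ are multiplied by positive numbers. Our results therefore apply to all profiles which satisfy (2)--(4) after such a scaling.

\section{Main results}\label{sec:results}

\subsection{The logarithmic law}

\begin{theorem}\label{thm:main}
There exist $C,c,n_0>0$, depending only on $\delta,\mu$, with the following property. If Assumption A holds and $n\ge n_0$, then $\per S>0$ and, on a possibly enlarged probability space, there is a standard Gaussian variable $g$ such that for all $t>0$,
\[
 \p\Big(\Big|\ln\frac{(\det A)^2}{\per S}+\ln n-\sqrt{2\ln n}\,g\Big|\ge t\Big)\le\frac Ct+\frac{C}{n^{c}}.
\]
\end{theorem}

\begin{cor}\label{cor:clt}
In the setting of Theorem \ref{thm:main},
\[
 \sup_{u\in\R}\Big|\p\Big(\frac{\ln(\det A)^2-\ln(n^{-1}\per S)}{\sqrt{2\ln n}}\le u\Big)-\p(g\le u)\Big|\le\frac{C}{(\ln n)^{1/4}}.
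\]
\end{cor}

\begin{remark}
If all $s_{ij}=1$, then $n^{-1}\per S=(n-1)!$ and we recover \eqref{eq:classical} under the moment assumption of \cite{BPZ}. We have not tried to optimize the rate of convergence, for which \cite{NV} gives a better bound in the case of equal variances and light tails.
\end{remark}

\subsection{Applications}\label{sec:applications}

Applied to flat profiles, the next statement is the conjecture of Costello and Vu.

\begin{cor}\label{cor:CV}
Fix $\delta,\mu$ and $\eta>0$. Under Assumption A, with probability tending to one as $n\to\infty$,
\[
 n^{-1-\eta}\le\frac{(\det A)^2}{\E(\det A)^2}\le n^{-1+\eta},\qquad
 n^{-1/2-\eta}\le\frac{|\det A|}{\E|\det A|}\le n^{\eta}.
\]
\end{cor}

The Godsil--Gutman and Barvinok estimators are $X=(\det A)^2$ with $\xi_{ij}$ being, respectively, random signs and standard Gaussian variables. Multiplying them by $n$ makes the approximation factor subpolynomial, and we can identify its order.

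\begin{cor}\label{cor:estimators}
If $S$ satisfies items (2)--(4) of Assumption A and $n$ is large, then for both estimators and all $u>0$,
\[
 \p\Big(e^{-u\sqrt{2\ln n}}\le\frac{nX}{\per S}\le e^{u\sqrt{2\ln n}}\Big)=\p(|g|\le u)+O\big((\ln n)^{-1/4}\big).
\]
\end{cor}

\begin{remark}
The corollary describes what a single determinant achieves. Permanents of nonnegative matrices can be approximated to arbitrary accuracy by the more involved algorithm of \cite{JSV}. We also note that the bounds of \cite{CV,RZ}, while much weaker, come with smaller exceptional probabilities than ours.
\end{remark}

\subsection{Discussion of the assumptions}\label{sec:discussion}

\subsubsection*{Four moments are needed}
Fix $p\in(2,4)$ and $\eta>0$ such that $\gamma:=1-(p-2)(1/2+\eta)>0$, and let $L=n^{1/2+\eta}$. Take $s_{ij}=1$ and i.i.d.\ symmetric $\xi_{ij}$ with $|\xi_{ij}|=L$ with probability $L^{-p}$ and $|\xi_{ij}|=b$ otherwise, where $b$ makes the variance equal to one. Then $\E|\xi_{ij}|^p\le2$ and, for large $n$, $1/2\le b^2\le1-n^{\gamma-1}/2$.

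The number $m$ of entries of size $L$ has mean $n^{\gamma-2\eta}$, so $m\le n^{\gamma-\eta}$ with probability $1-o(1)$. Since $(n-k)!\le n!(e/n)^k$, on this event the conditional mean of $(\det A)^2$ given all $|\xi_{ij}|$ equals
\[
 \per(\xi_{ij}^2)\le\sum_{k\le n}\binom mk L^{2k}b^{2(n-k)}(n-k)!
 \le n!\,b^{2n}\Big(1+\frac{eL^2}{b^2n}\Big)^m\le n!\,e^{-n^\gamma/3}.
\]
By Markov's inequality, $(\det A)^2\le e^{-n^\gamma/4}\,\E(\det A)^2$ with probability $1-o(1)$. Thus \eqref{eq:CV} is false under a bound on the $p$-th moments only, even for equal variances.

\subsubsection*{Connectivity is needed}
Let $S$ consist of two diagonal blocks of ones of size $n/2$. All items of Assumption A except (4) hold. Theorem \ref{thm:main} applied to each block gives
\[
 \ln\frac{(\det A)^2}{\per S}=-2\ln n+2\sqrt{\ln n}\,g+O_\p(1),
\]
which is a different law. In particular, the minimum degree $(1/2+\eta)n$ in our second example cannot be lowered to $n/2$. For the identity profile and Gaussian entries the ratio is exponentially small, by the law of large numbers.

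\section{Proof of the main theorem}\label{sec:proofs}

Throughout this section Assumption A is in force and $n$ is large. Let $\F_k=\sigma(\xi_1,\ldots,\xi_k)$ and
\[
 M_k=\E\big[(\det A)^2\,\big|\,\F_k\big],\qquad r_k=n-k+1 .
\]
Thus $M_0=\per S$ and $M_n=(\det A)^2$. Let $z_k$ be the vector of cofactors of the $k$-th row, so that $\det A=\langle z_k,x_k\rangle$. It is a function of the other rows and is orthogonal to each of them. Consequently, on the event $\{M_{k-1}>0\}$,
\begin{equation}\label{eq:K}
 \frac{M_k}{M_{k-1}}=\langle K_k\xi_k,\xi_k\rangle,\qquad\textrm{where }
 K_k=\frac{\Sigma_k^{1/2}\,\E[z_kz_k^T\,|\,\F_{k-1}]\,\Sigma_k^{1/2}}{M_{k-1}} .
\end{equation}
On this event $x_1,\ldots,x_{k-1}$ are linearly independent, and so
\begin{equation}\label{eq:K-basic}
 K_k\ge0,\qquad\tr K_k=1,\qquad\rank K_k\le r_k .
\end{equation}

This row by row decomposition goes back to Barvinok \cite{Ba99}, who used a bound valid for all quadratic forms and lost a constant factor for each row. We will show that $K_k$ is close to the flattest matrix allowed by \eqref{eq:K-basic}. Section \ref{sec:averaging} bounds $K_k$ in terms of the condition numbers of the $\Sigma_i$ on the orthogonal complement of the exposed rows. Section \ref{sec:kernel} shows that these condition numbers tend to one, and Section \ref{sec:forms} combines the two facts. In Section \ref{sec:products} we analyse the product of the forms \eqref{eq:K}, splitting each of them into its diagonal and off-diagonal part as in \cite{Gi,NV,BPZ}.

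\subsection{Auxiliary lemmas}

The proofs of the four lemmas in this section are given in the Appendix.

\begin{lemma}\label{le:small-ball}
Let $Y=\sum_ja_j\xi_{ij}$ for some $i$, and suppose that $\sigma^2=\sum_ja_j^2>0$. Then $\p(|Y|\ge\sigma/2)\ge1/(2\mu)$ and, for all $t\in\R$ and $u\ge0$,
\[
 \p(|Y-t|\le u)\le C\,\frac{u+\max_j|a_j|}{\sigma}.
\]
\end{lemma}

For the next two lemmas fix a positive integer $R$, a deterministic subspace $V\subseteq\R^n$ with $\dim V\le R$ and a set $I\subseteq[n]$ with $|I|\le R$. For $\tau,\theta\in(0,1]$ we say that $v\in V$ is $(\tau,\theta)$-\emph{detected} if $|\langle x_l,v\rangle|>\tau$ for more than $\theta R$ indices $l\in I$. A detected vector cannot be orthogonal to all $x_l$, $l\in I$. We denote by $\Omega(\theta)$ the event that for every $w\in V$,
\[
 \big|\{l\in I\colon|\langle x_l,w\rangle|>6\|w\|_2/\theta\}\big|\le\theta R .
\]
Counting rows, as in the small ball method of \cite{KM}, gives exponentially small exceptional probabilities in spite of heavy tails.

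\begin{lemma}\label{le:detection}
\emph{(a)} $\p(\Omega(\theta))\ge1-\exp(-\theta^2R/2)$.

\emph{(b)} Assume that $\Omega(\theta/2)$ holds. If $v$ is $(\tau,\theta)$-detected, then every $u\in V$ with $\|u-v\|_2\le\tau\theta/24$ is $(\tau/2,\theta/2)$-detected. If all unit vectors in a finite union $\mathcal U$ of subspaces of $V$ are $(\tau,\theta)$-detected, then every unit vector $u\in V$ with $\dist(u,\mathcal U)\le\tau\theta/48$ is $(\tau/2,\theta/2)$-detected.

\emph{(c)} Let $a\in(0,1]$ and let $v\in V$ satisfy $\langle\Sigma_lv,v\rangle\ge a$ for at least $aR$ indices $l\in I$. Then $v$ is $(\sqrt a/4,a/(4\mu))$-detected with probability at least $1-\exp(-aR/(16\mu))$.
\end{lemma}

\begin{lemma}\label{le:net}
For every $\nu\in(0,1]$ and $C_1\ge1$ there is $\tau=\tau(\nu,C_1)\in(0,1]$ with the following property. Let $\mathcal S\subseteq V$ be a set of unit vectors contained in the union of at most $2^R$ subspaces of dimension at most $d$. Assume that for each $v\in\mathcal S$ there are at least $d+\nu R$ indices $l\in I$ such that
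\begin{equation}\label{eq:net-assumption}
 \p(|\langle x_l,v\rangle|\le2\tau)\le3C_1\tau .
\end{equation}
Then with probability at least $1-2\exp(-\nu^2R/32)$ all vectors in $\mathcal S$ are $(\tau,\nu/4)$-detected.
\end{lemma}

The condition \eqref{eq:net-assumption} holds in particular if $\p(|\langle x_l,v\rangle|\le u)\le C_1(u+h)$ for all $u\ge 0$, with some $h\le\tau$. This is the form in which Lemma \ref{le:small-ball} will provide it.

The last lemma ensures that exponentially rare events contribute little to $\E(\det A)^2$.

\begin{lemma}\label{le:fourth}
We have $\per S\ge c^nn!$. Moreover, for every $\theta>0$ and all $n\ge n(\theta,\delta,\mu)$,
\[
 \E(\det A)^4\le e^{\theta n}(\per S)^2 .
\]
\end{lemma}

\subsection{Integrating out the rows}\label{sec:averaging}

For $I\subseteq[n]$ let $V(I)$ be the orthogonal complement of $\{x_l\colon l\in I\}$. The following proposition is the core of the argument. It may be read as a statement about mixed discriminants of well-conditioned matrices, which were studied from another angle in \cite{Ba16}.

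\begin{prop}\label{prop:averaging}
Let $k\in T\subseteq[n]$, $\G=\sigma(\xi_l\colon l\notin T)$, and let $P$ be the orthogonal projection onto $V([n]\setminus T)$. Suppose that on some event in $\G$ we have
\[
 \sigma_lP\le P\Sigma_lP\le\kappa\sigma_lP\quad\textrm{for all }l\in T,
\]
with $\G$-measurable $\sigma_l>0$ and $\kappa\ge1$. Then on this event
\[
 \E[z_kz_k^T\,|\,\G]\le\frac{\kappa}{\sigma_k|T|}\,\E[(\det A)^2\,|\,\G]\,P .
\]
\end{prop}

\begin{proof}
Freeze the rows outside $T$; all expectations below are with respect to the other rows. Since $z_k$ lies in the range of $P$, it is enough to bound $\E\langle z_k,e\rangle^2$ for a unit vector $e$ in this range.

For $l\in T$ the vector $x_l-Px_l$ is in the span of the frozen rows. Hence we may replace $x_l$ by $Px_l$ in all determinants which contain these rows. By homogeneity we may also divide it by $\sqrt{\sigma_l}$. We are thus reduced to independent centered rows $y_l$, $l\in T$, with covariance matrices $P\le\Lambda_l\le\kappa P$. Let $D$ be the second moment of the determinant, and $b_l$ the second moment of the determinant in which $y_l$ has been replaced by $e$. We have to show that
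\begin{equation}\label{eq:bk}
 b_k\le\kappa D/|T| .
\end{equation}

The squared determinant is a quadratic form in each row, so $D$ and $b_l$ depend only on the covariances. As $\Lambda_l\ge ee^T$, we may therefore assume that $y_l=y_l'+g_le$, where $y_l'$ is Gaussian with covariance $\Lambda_l-ee^T$, $g_l$ is standard Gaussian, and all these variables are independent. Expand the determinant by multilinearity. The terms with two rows equal to $e$ vanish, and we are left with
\[
 d_0+\sum_{l\in T}g_ld_l .
\]
Here $d_0$ is the determinant with rows $y'_m$, $m\in T$, and $d_l$ is obtained from it by replacing $y_l'$ with $e$. Adding multiples of $e$ to the other rows does not change $d_l$, so $\E d_l^2=b_l$. The $g_l$ are independent of $d_0$ and of all $d_m$, which gives
\begin{equation}\label{eq:sum-b}
 D=\E d_0^2+\sum_{l\in T}b_l\ge\sum_{l\in T}b_l .
\end{equation}

Now fix $l\in T\setminus\{k\}$. Consider the determinant with $e$ in row $k$, a deterministic vector $y$ in row $l$ and $y_m$ in the rows $m\in T\setminus\{k,l\}$. Its second moment equals $\langle Qy,y\rangle$ for some matrix $Q\ge0$. Then $b_k=\tr(Q\Lambda_l)$ and, after exchanging two rows, $b_l=\tr(Q\Lambda_k)$. Since $\Lambda_l\le\kappa\Lambda_k$, we get $b_k\le\kappa b_l$. Together with \eqref{eq:sum-b} this proves \eqref{eq:bk}.
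\end{proof}

\subsection{The orthogonal complement of the exposed rows}\label{sec:kernel}

For a nonzero subspace $V$ define, with $u,v$ ranging over the unit vectors of $V$,
\[
 \alpha(V)=\min_{i,v}\langle\Sigma_iv,v\rangle,\qquad
 \omega(V)=\max_{i,u,v}\big(\langle\Sigma_iu,u\rangle-\langle\Sigma_iv,v\rangle\big),\qquad
 \Delta(V)=\max_{j,v}v_j^2 .
\]
When $V$ is replaced by a subspace, $\alpha$ does not decrease, and $\omega,\Delta$ do not increase. Note that $\Delta(V)$ is the largest diagonal entry of the projection onto $V$.

We first bound $\alpha$ from below. This is immediate for flat profiles. In general we use an induction on sparsity in the manner of \cite{RV,RZ}.

\begin{prop}\label{prop:alpha}
There exist $\varepsilon,\alpha_0,c_1\in(0,1)$, depending only on $\delta,\mu$, such that for every $I\subseteq[n]$ with $(1-\varepsilon)n\le|I|<n$,
\[
 \p\big(\alpha(V(I))<\alpha_0\big)\le e^{-c_1n}.
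\]
\end{prop}

\begin{proof}
We use Lemmas \ref{le:detection} and \ref{le:net} with $V=\R^n$ and $R=n$. Let $H(m)$ be the statement that for some constants $\tau,\theta,C,c>0$, with probability at least $1-Ce^{-cn}$ all $m$-sparse unit vectors are $(\tau,\theta)$-detected.

\medskip
\noindent\textbf{1. Very sparse vectors.} Assume that $\varepsilon\le\delta^2/4$. For a unit vector $v$, item (3) of Assumption A gives $\sum_l\langle\Sigma_lv,v\rangle\ge\delta^2n$. Each summand is at most one, so at least $\delta^2n/2$ of them are not smaller than $\delta^2/2$. Therefore Lemma \ref{le:detection}(c) applies to $v$ with $a=\delta^2/4$; let $\tau,\theta$ be the parameters it gives. The set of $\gamma n$-sparse unit vectors has a $\tau\theta/24$-net of cardinality at most $(72e/(\gamma\tau\theta))^{\gamma n}$. For a small $\gamma=\gamma(\delta,\mu)\in(0,1/2)$ this is at most $\exp(an/(32\mu))$. The union bound and Lemma \ref{le:detection}(a),(b) give $H(\gamma n)$.

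\medskip
\noindent\textbf{2. The induction step.} Put $\nu=\delta\gamma/8$ and $\varepsilon=\min(\delta^2/4,\nu)$. We claim that $H(m)$ implies $H(m+\nu n)$ whenever $\gamma n\le m\le(1-\delta)n$.

Let $\tau,\theta$ be given by $H(m)$ and let $\eta=\tau\theta/48$. By Lemma \ref{le:detection}(a),(b), with probability at least $1-Ce^{-cn}$ all unit vectors within distance $\eta$ of an $m$-sparse vector are $(\tau/2,\theta/2)$-detected. Let $\mathcal S$ be the set of the remaining $(m+\nu n)$-sparse unit vectors.

Every $v\in\mathcal S$ has more than $m$ coordinates with $|v_j|>\eta/\sqrt n$. Hence the set
\[
 J=\{j\colon\eta/\sqrt n<|v_j|\le n^{-1/4}\}
\]
has at least $m-\sqrt n$ elements. By item (4), $|N(J)|\ge m+4\nu n$ for large $n$, and so $|N(J)\cap I|\ge m+3\nu n$. For $l\in N(J)$ the sum $\sum_{j\in J}\sqrt{s_{lj}}v_j\xi_{lj}$ has coefficients bounded by $n^{-1/4}$ and variance at least $\delta\lfloor\delta|J|\rfloor\eta^2/n\ge c$. Conditioning on $\xi_{lj}$, $j\notin J$, and using Lemma \ref{le:small-ball}, we obtain
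\[
 \p(|\langle x_l,v\rangle|\le u)\le C(u+n^{-1/4}).
\]
The set $\mathcal S$ is contained in at most $2^n$ coordinate subspaces of dimension at most $d=m+\nu n$. Lemma \ref{le:net} now proves the claim.

\medskip
\noindent\textbf{3. Conclusion.} After at most $1/\nu$ steps we arrive at $H((1-\delta)n)$. By Lemma \ref{le:detection}(a),(b) there is a constant $\eta'>0$ such that, with probability at least $1-Ce^{-cn}$, every unit vector $v\in V(I)$ is at distance at least $\eta'$ from all $(1-\delta)n$-sparse vectors. By item (3), for every $i$ we then have $\sum_{j\colon s_{ij}\ge\delta}v_j^2\ge\eta'^2$, and thus $\langle\Sigma_iv,v\rangle\ge\delta\eta'^2=:\alpha_0$.
\end{proof}

From now on let
\[
 R_0=\lfloor\varepsilon n\rfloor-1,\qquad k_0=n-R_0 .
\]
Put $V_0=\R^n$ and let $V_k$ be a hyperplane of $V_{k-1}$ orthogonal to $x_k$. If it is not unique, we choose it by a fixed measurable rule. Thus $V_k$ is $\F_k$-measurable, $\dim V_{k-1}=r_k$ and $V_k\subseteq V([k])$, with equality when $M_k>0$.

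The next proposition says that on $V_k$ all the covariances become scalar. This is the reason why the limit law does not depend on the profile.

\begin{prop}\label{prop:isotropy}
There is $\beta=\beta(\delta,\mu)\in(0,1]$ such that with probability at least $1-Ce^{-c\sqrt n}$, for all $k_0<k\le n$,
\[
 \alpha(V_{k-1})\ge\alpha_0,\qquad\omega(V_{k-1})+\Delta(V_{k-1})\le C(r_k/n)^\beta .
\]
\end{prop}

\begin{proof}
\textbf{1. A single scale.} Let $4\le R\le R_0$ and $R'=\lfloor R/4\rfloor$. Condition on $\F_{n-R}$ and put $V=V_{n-R}$, $V'=V_{n-R'}$ and $I=\{n-R+1,\ldots,n-R'\}$, so that $3R/4\le|I|\le R$. Let $P$ be the projection onto $V$ and assume that $\alpha(V)\ge\alpha_0$. We claim that there are constants $c_2,\Delta_0\in(0,1)$ such that with conditional probability at least $1-Cne^{-cR}$,
\begin{align}
 \Delta(V')&\le(1-c_2)\Delta(V),\label{eq:Delta-step}\\
 \omega(V')&\le(1-c_2)\omega(V)\quad\textrm{provided that }\Delta(V)\le\Delta_0.\label{eq:omega-step}
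\end{align}

No vector of $V'$ is detected. Hence, by Lemma \ref{le:detection}(b), if $\Omega(\theta/2)$ holds and all unit vectors of a subspace $H\subseteq V$ are $(\tau,\theta)$-detected, then
\begin{equation}\label{eq:angle}
 \dist(u,H)\ge\eta:=\tau\theta/48\quad\textrm{for all unit vectors }u\in V'.
\end{equation}

To prove \eqref{eq:Delta-step}, let $e_j$ be a coordinate vector with $Pe_j\ne0$, let $h=Pe_j/\|Pe_j\|_2$ and let $H$ be the span of $h$. Lemma \ref{le:detection}(c) with $a=\min(\alpha_0,3/4)$ shows that \eqref{eq:angle} holds with a constant $\eta$, outside an event of probability $Ce^{-cR}$. For a unit vector $u\in V'$ we then have
\[
 u_j^2=\|Pe_j\|_2^2\langle u,h\rangle^2\le(1-\eta^2)\Delta(V).
\]
If $Pe_j=0$, then $u_j=0$. It remains to take the union bound over $j$.

To prove \eqref{eq:omega-step}, fix $i$ and let $\lambda_-\le\lambda_+$ be the extreme eigenvalues of $P\Sigma_iP$ on $V$. We may assume that they are different. Write $V=H_+\oplus H_-$, where $H_+$ is the spectral subspace corresponding to eigenvalues greater than $(\lambda_-+\lambda_+)/2$ and $H_-$ to the remaining ones. One of these subspaces, call it $H$, has dimension at most $R/2$. By Lemma \ref{le:small-ball}, for every unit vector $v\in H$ and $l\in I$,
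\[
 \p(|\langle x_l,v\rangle|\le u)\le C\big(u+\sqrt{\Delta(V)}\big).
\]
If $\Delta_0$ is small enough, Lemma \ref{le:net} applies with $d=R/2$ and $\nu=1/4$. So again \eqref{eq:angle} holds with a constant $\eta$, outside an event of probability $Ce^{-cR}$. In other words, every unit vector $u\in V'$ has a component of length at least $\eta$ in the other spectral subspace. Consequently, for all such $u$,
\begin{align*}
 \langle\Sigma_iu,u\rangle&\le\lambda_+-\eta^2(\lambda_+-\lambda_-)/2\quad\textrm{if }H=H_+,\\
 \langle\Sigma_iu,u\rangle&\ge\lambda_-+\eta^2(\lambda_+-\lambda_-)/2\quad\textrm{if }H=H_-.
\end{align*}
In both cases the oscillation of this quadratic form on the unit sphere of $V'$ is at most $(1-\eta^2/2)(\lambda_+-\lambda_-)$. The union bound over $i$ gives \eqref{eq:omega-step}.

\medskip
\noindent\textbf{2. Iteration.} By Proposition \ref{prop:alpha}, with probability at least $1-e^{-c_1n}$ we have $\alpha(V_{k_0})\ge\alpha_0$, and this bound passes to all later $V_k$. Let $R_{m+1}=\lfloor R_m/4\rfloor$ and let $m_*$ be the first index with $R_{m_*}<\sqrt n$. Apply the first step with $R=R_0,\ldots,R_{m_*-1}$. The total exceptional probability is at most $Ce^{-c\sqrt n}$. By \eqref{eq:Delta-step} the condition $\Delta\le\Delta_0$ is met after a bounded number of scales. Since $\omega,\Delta\le1$, we obtain
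\[
 \omega(V_{n-R_m})+\Delta(V_{n-R_m})\le C(1-c_2)^m,\qquad m\le m_* .
\]
Given $r=r_k\le R_0$, take the largest $m\le m_*$ with $R_m\ge r$. Then $V_{k-1}\subseteq V_{n-R_m}$. Moreover $8^{-m-1}R_0\le\max(r,\sqrt n)\le\sqrt{rn}$, so $(1-c_2)^m\le C(r/n)^\beta$ for a suitable $\beta$.
\end{proof}

\subsection{The averaged quadratic forms}\label{sec:forms}

Put $q_k=(r_k/n)^\beta$. Given $C_0\ge2$, we call a symmetric $n\times n$ matrix $K$ $k$-\emph{admissible} if
\begin{equation}\label{eq:admissible}
 K\ge0,\quad\tr K=1,\quad\rank K\le r_k,\quad\|K\|_{op}\le\frac{1+C_0q_k}{r_k},\quad\max_jK(j,j)\le\frac{C_0q_k}{r_k}.
\end{equation}
Such matrices exist. The discrete cosine basis of $\R^n$ is orthonormal and has entries bounded by $\sqrt{2/n}$, so one may take $1/r_k$ times the projection onto the span of $r_k$ of its vectors.

\begin{prop}\label{prop:admissible}
There is $C_0=C_0(\delta,\mu)$ such that with probability at least $1-Ce^{-c\sqrt n}$, the matrix $K_k$ is $k$-admissible for every $k$ with $M_{k-1}\ge\exp(-n^{3/4})M_0$.
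\end{prop}

\begin{proof}
In view of \eqref{eq:K-basic} only the last two conditions in \eqref{eq:admissible} have to be verified.

\medskip
\noindent\textbf{1. The case $k>k_0$.} We work on the event of Proposition \ref{prop:isotropy}. Let $P$ be the projection onto $V_{k-1}=V([k-1])$. Apply Proposition \ref{prop:averaging} with $T=\{k,\ldots,n\}$, with $\sigma_l\ge\alpha_0$ equal to the smallest eigenvalue of $P\Sigma_lP$ on $V_{k-1}$, and with $\kappa=1+\omega(V_{k-1})/\alpha_0\le1+Cq_k$. It gives
\[
 K_k\le\frac{\kappa}{\sigma_kr_k}\Sigma_k^{1/2}P\Sigma_k^{1/2}.
\]
Since $\|\Sigma_k^{1/2}P\Sigma_k^{1/2}\|_{op}=\|P\Sigma_kP\|_{op}\le\kappa\sigma_k$, we get
\[
 \|K_k\|_{op}\le\frac{\kappa^2}{r_k}\le\frac{1+Cq_k}{r_k},\qquad
 K_k(j,j)\le\frac{\kappa\Delta(V_{k-1})}{\alpha_0r_k}\le\frac{Cq_k}{r_k}.
\]

\medskip
\noindent\textbf{2. The case $k\le k_0$.} Now $q_k\ge c$, so it suffices to prove that $\|K_k\|_{op}\le C/n$. The covariances may be degenerate on $V_{k-1}$, and we therefore integrate in two stages. Let
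\[
 T_k=\{k\}\cup\{k_0+1,\ldots,n\},\qquad\G_k=\sigma(\xi_l\colon l\notin T_k)\supseteq\F_{k-1},
\]
and let $B_k=\{\alpha(V([n]\setminus T_k))<\alpha_0\}\in\G_k$. As $|T_k|=\lfloor\varepsilon n\rfloor$, Proposition \ref{prop:alpha} gives $\p(B_k)\le e^{-c_1n}$.

The matrix $N_k=\Sigma_k^{1/2}\E[z_kz_k^T|\G_k]\Sigma_k^{1/2}$ is positive semidefinite and has trace $\E[(\det A)^2|\G_k]$. On $B_k$ we bound its norm by its trace. On the complement of $B_k$ we use Proposition \ref{prop:averaging} with $\sigma_l=\alpha_0$ and $\kappa=1/\alpha_0$. This yields
\[
 \|N_k\|_{op}\le\Big(\frac Cn+\1_{B_k}\Big)\E[(\det A)^2\,|\,\G_k].
\]
Since $M_{k-1}K_k=\E[N_k|\F_{k-1}]$, Jensen's inequality gives
\begin{equation}\label{eq:early}
 \|K_k\|_{op}\le\frac Cn+\frac{\E[(\det A)^2\1_{B_k}\,|\,\F_{k-1}]}{M_{k-1}} .
\end{equation}
By the Cauchy--Schwarz inequality and Lemma \ref{le:fourth} with $\theta=c_1/2$, we have $\E(\det A)^2\1_{B_k}\le e^{-c_1n/4}M_0$. By Markov's inequality and the union bound, with probability at least $1-e^{-cn}$ the numerator in \eqref{eq:early} is at most $n^{-1}\exp(-n^{3/4})M_0$ for all $k\le k_0$. On this event $\|K_k\|_{op}\le C/n$ whenever $M_{k-1}\ge\exp(-n^{3/4})M_0$.
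\end{proof}

\subsection{Products of quadratic forms}\label{sec:products}

We use the Skorokhod embedding in the following form \cite[Theorem A.1]{HH}. Let $W_1,\ldots,W_n$ be martingale differences with finite fourth moments. On some probability space there are a Brownian motion $B$, a filtration $(\mathcal H_k)$ and nonnegative $\mathcal H_k$-measurable variables $\tau_k$ with the following properties. The increments $W_k'$ of the sequence $B(\tau_1+\dots+\tau_k)$ have the same joint law as the $W_k$, and
\[
 \E[\tau_k|\mathcal H_{k-1}]=\E[W_k'^2|W_1',\ldots,W_{k-1}'],\qquad\E\tau_k^2\le C\,\E W_k^4 ,
\]
where $C$ is universal.

\begin{prop}\label{prop:products}
For $k\le n$ let $Q_k$ be an $\F_{k-1}$-measurable matrix which is almost surely $k$-admissible, and let $\rho_k=\langle Q_k\xi_k,\xi_k\rangle$. Then
\begin{equation}\label{eq:crude}
 \p\Big(\sum_{k=1}^n|\ln\rho_k|>n^{3/4}\Big)\le Cn^{-c}.
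\end{equation}
Moreover, on an enlarged probability space there is a standard Gaussian variable $g$ such that for all $t>0$,
\begin{equation}\label{eq:coupling}
 \p\Big(\Big|\sum_{k=1}^n\ln\rho_k+\ln n-\sqrt{2\ln n}\,g\Big|\ge t\Big)\le\frac Ct+Cn^{-c}.
\end{equation}
\end{prop}

\begin{proof}
We write $\E_k,\p_k$ for conditioning on $\F_{k-1}$ and omit the index $k$ in $r_k,q_k$. We will use repeatedly that $\sum_k\sqrt{q_k}/r_k\le C$.

\medskip
\noindent\textbf{1. Moments.} Write $\rho_k=1+U_k+W_k$, where
\[
 U_k=\sum_jQ_k(j,j)(\xi_{kj}^2-1),\qquad W_k=\sum_{j\ne l}Q_k(j,l)\xi_{kj}\xi_{kl}.
\]
Both sequences are martingale differences. By \eqref{eq:admissible},
\[
 \frac1r\le\tr Q_k^2\le\|Q_k\|_{op}\le\frac{1+C_0q}r,\qquad\sum_jQ_k(j,j)^2\le\frac{C_0q}r .
\]
Since $\E_kW_k^2=2\sum_{j\ne l}Q_k(j,l)^2$, it follows that
\begin{equation}\label{eq:moments}
 \E_kU_k^2\le\frac{Cq}r,\qquad\Big|\E_kW_k^2-\frac2r\Big|\le\frac{Cq}r,\qquad\E_kW_k^4\le\frac C{r^2}.
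\end{equation}
For the last bound write $W_k=2\sum_j\xi_{kj}\sum_{l<j}Q_k(j,l)\xi_{kl}$ and apply twice Burkholder's inequality $\|\sum d_j\|_4^2\le C\sum\|d_j\|_4^2$ for martingale differences.

\medskip
\noindent\textbf{2. Lower tails.} For independent $X_j\ge0$, the inequality $e^{-x}\le1-x+x^2/2$ gives
\[
 \p\Big(\sum_j(X_j-\E X_j)\le-t\Big)\le\exp\Big(-\frac{t^2}{2\sum_j\E X_j^2}\Big).
\]
Thus $\p_k(U_k\le-1/4)\le e^{-cr}$, and by the last bound in \eqref{eq:moments},
\begin{equation}\label{eq:half}
 \p_k(\rho_k<1/2)\le C/r^2 .
\end{equation}
Next let $v$ be a unit eigenvector for the largest eigenvalue of $Q_k$. This eigenvalue is at least $1/r$, so $\rho_k\ge\langle v,\xi_k\rangle^2/r$ and $v_j^2\le rQ_k(j,j)\le C_0q$. By Lemma \ref{le:small-ball},
\begin{equation}\label{eq:rho-small}
 \p_k(\rho_k\le u)\le C(\sqrt{ur}+\sqrt q),\qquad u\ge0 .
\end{equation}
Put $p_k=\min(r^{-2},\sqrt q)\le r^{-3/2}q^{1/8}$, so that $\sum_kp_k\le Cn^{-\beta/8}$. By \eqref{eq:half} and \eqref{eq:rho-small} we have $\p(\rho_k<n^{-2})\le Cp_k$. Hence the event $\mathcal E=\{\min_k\rho_k\ge n^{-2}\}$ has probability at least $1-Cn^{-\beta/8}$. Integrating the same two estimates,
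\begin{align}\label{eq:log-part}
 \E|\ln\rho_k|\1_{\{n^{-2}\le\rho_k<1/2\}}
 &\le C\int_0^{2\ln n}\min\big(r^{-2},\sqrt re^{-u/2}+\sqrt q\big)\,du\\
 &\le C\big(r^{-3/2}+p_k\ln n\big).\notag
\end{align}

\medskip
\noindent\textbf{3. Expansion of the logarithm.} Let $Z_k=\ln\rho_k-U_k-W_k+W_k^2/2$. For $u\ge-1/2$ we have $|\ln(1+u)-u+u^2/2|\le C\min(u^2,|u|^3)$. For $u=U_k+W_k$ this minimum is at most $4U_k^2+8|W_k|^3$. Therefore
\[
 |Z_k|\le C\big(U_k^2+|U_kW_k|+|W_k|^3\big)\quad\textrm{if }\rho_k\ge1/2 .
\]
If $\rho_k<1/2$, then $|U_k+W_k|\le1$ and so $|Z_k|\le C(|\ln\rho_k|+|W_k|^3)$. By \eqref{eq:moments} and \eqref{eq:log-part},
\begin{equation}\label{eq:Z}
 \E\1_{\mathcal E}\sum_k|Z_k|\le C\sum_k\Big(\frac{\sqrt{q_k}}{r_k}+r_k^{-3/2}+p_k\ln n\Big)\le C .
\end{equation}
Together with \eqref{eq:moments} this gives $\E\1_{\mathcal E}\sum_k|\ln\rho_k|\le C\sqrt n$, and \eqref{eq:crude} follows by Markov's inequality.

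Now write
\[
 \sum_k\ln\rho_k=\sum_kW_k-\frac12\sum_k\E_kW_k^2+\sum_kU_k-\frac12\sum_k(W_k^2-\E_kW_k^2)+\sum_kZ_k .
\]
By \eqref{eq:moments}, $\sum_k\E_kW_k^2=2\ln n+O(1)$ almost surely, while the third and fourth sums are martingales with bounded variance. Using also \eqref{eq:Z}, we obtain
\begin{equation}\label{eq:reduction}
 \p\Big(\Big|\sum_k\ln\rho_k+\ln n-\sum_kW_k\Big|\ge t\Big)\le\frac Ct+Cn^{-c}.
\end{equation}

\medskip
\noindent\textbf{4. Gaussian approximation.} Apply the Skorokhod embedding to $(W_k)$ and let $T=\sum_k\tau_k$, $T_0=2\ln n$. The bounds \eqref{eq:moments} are deterministic, so they remain valid under conditioning on $W_1,\ldots,W_{k-1}$ only. Hence $\sum_k\E[\tau_k|\mathcal H_{k-1}]=T_0+O(1)$ and $\sum_k\E\tau_k^2\le C$, which implies $\E|T-T_0|\le C$. By the reflection principle,
\[
 \p(|B(T)-B(T_0)|\ge t)\le\p(|T-T_0|>t)+\p\Big(\sup_{s\ge0,\,|s-T_0|\le t}|B(s)-B(T_0)|\ge t\Big)\le\frac Ct+8e^{-t/2}.
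\]
Set $g=B(T_0)/\sqrt{T_0}$. Using the conditional law of $g$ given $(W_k')$ and an independent uniform variable, we can realize $g$ on an extension of the original probability space, jointly with $(W_k)$. Then \eqref{eq:coupling} follows from \eqref{eq:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{le:fourth}, $M_0=\per S>0$. Define $Q_k=K_k$ if $M_{k-1}>0$ and $K_k$ is $k$-admissible. Otherwise let $Q_k$ be a fixed deterministic $k$-admissible matrix. Then Proposition \ref{prop:products} applies to $(Q_k)$.

Consider the intersection of the event of Proposition \ref{prop:admissible} with $\{\sum_k|\ln\rho_k|\le n^{3/4}\}$. It has probability at least $1-Cn^{-c}$. We claim that on this event
\[
 M_k=M_0\rho_1\cdots\rho_k\quad\textrm{for all }k\le n .
\]
This is clear for $k=0$. If it holds for $k-1$, then $M_{k-1}\ge\exp(-n^{3/4})M_0$. So $K_k$ is $k$-admissible, $Q_k=K_k$, and $M_k=M_{k-1}\rho_k$ by \eqref{eq:K}.

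For $k=n$ the claim gives $\ln((\det A)^2/\per S)=\sum_k\ln\rho_k$, and the theorem follows from \eqref{eq:coupling}.
\end{proof}

\section{Proofs of the corollaries}\label{sec:applications-proofs}

\begin{proof}[Proof of Corollary \ref{cor:clt}]
The density of $g$ is bounded. By Theorem \ref{thm:main} the supremum is therefore at most $C(t^{-1}+n^{-c}+t/\sqrt{\ln n})$ for every $t>0$. Take $t=(\ln n)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CV}]
The first pair of inequalities follows from Corollary \ref{cor:clt} and the equality $\E(\det A)^2=\per S$. In the second pair, the lower bound follows from the first one and $\E|\det A|\le(\E(\det A)^2)^{1/2}$. The upper bound is Markov's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:estimators}]
Random signs and standard Gaussian variables satisfy item (1) of Assumption A with $\mu=3$, so Corollary \ref{cor:clt} applies.
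\end{proof}

\appendix
\section{Additional proofs}

\begin{proof}[Proof of Lemma \ref{le:small-ball}]
We have $\E Y^4\le\mu\sigma^4$, so the Paley--Zygmund inequality gives $\p(Y^2\ge\sigma^2/4)\ge9/(16\mu)$. By the Berry--Esseen theorem, the distribution function of $Y/\sigma$ differs from the standard Gaussian one by at most $C\sigma^{-3}\sum_j|a_j|^3\le C\max_j|a_j|/\sigma$. This implies the second estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:detection}]
(a) Let $L=6/\theta$ and
\[
 Z=\sup_{w\in V,\,\|w\|_2\le1}\sum_{l\in I}\min(|\langle x_l,w\rangle|/L,1).
\]
It suffices to show that $Z\le\theta R$ with the required probability. Let $P$ be the projection onto $V$ and let $\varepsilon_l$ be independent random signs. By symmetrization and the contraction principle (see \cite{LT}),
\[
 \E Z\le\frac RL+\frac2L\E\Big\|\sum_{l\in I}\varepsilon_lPx_l\Big\|_2
 \le\frac RL+\frac2L\Big(\sum_{l\in I}\tr P\Sigma_lP\Big)^{1/2}\le\frac{3R}L=\frac{\theta R}2 .
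\]
Changing one row changes $Z$ by at most one. The bounded difference inequality thus gives $\p(Z>\theta R)\le\exp(-\theta^2R/2)$.

(b) On $\Omega(\theta/2)$, at most $\theta R/2$ indices satisfy $|\langle x_l,u-v\rangle|>\tau/2$. This proves the first assertion. For the second one, note that $\|u-w/\|w\|_2\|_2\le2\|u-w\|_2$ for a unit vector $u$ and $w\ne0$.

(c) By Lemma \ref{le:small-ball}, the number of $l\in I$ with $|\langle x_l,v\rangle|>\sqrt a/4$ is a sum of independent indicators with mean $m\ge aR/(2\mu)$. By Chernoff's bound it exceeds $m/2$ with probability at least $1-e^{-m/8}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:net}]
We may assume that $\mathcal S$ is nonempty, so that $d\le R$. Let $\theta=\nu/4$, $L=6/\theta$ and $\tau\le1/(3C_1)$. The volumetric bound gives a $\tau/L$-net $\mathcal N\subseteq\mathcal S$ of cardinality at most $2^R(3L/\tau)^d$.

Suppose that $\Omega(\theta)$ holds and that some $v\in\mathcal S$ is not $(\tau,\theta)$-detected. If $v'\in\mathcal N$ is the nearest point to $v$, then $|\langle x_l,v'\rangle|>2\tau$ for at most $2\theta R$ indices $l\in I$. Thus at least $d+\nu R/2$ of the indices for which $v'$ satisfies \eqref{eq:net-assumption} have $|\langle x_l,v'\rangle|\le2\tau$. By independence and the union bound, the probability that this happens for some $v'\in\mathcal N$ is at most
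\[
 2^R(3L/\tau)^d\cdot2^R(3C_1\tau)^{d+\nu R/2}\le(36LC_1)^R(3C_1\tau)^{\nu R/2}.
\]
This is at most $e^{-R}$ if $\tau$ is small enough. It remains to use Lemma \ref{le:detection}(a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:fourth}]
Let $e(I,J)$ be the number of neighbouring pairs in $I\times J$ and let $\gamma=\delta^4/8$. We first check that for all sets $I$ of rows and $J$ of columns,
\begin{equation}\label{eq:cut}
 e(I,J)\ge\gamma n(|I|+|J|-n).
\end{equation}
We may assume that $|I|+|J|>n$. If $|J|\le\delta n/2$, then every column has at least $\delta n/2$ neighbours in $I$, so $e(I,J)\ge|J|\delta n/2$, which suffices. The case $|I|\le\delta n/2$ is symmetric. Otherwise item (4) gives $|I\cap N(J)|\ge\min(\delta|J|,|I|)\ge\delta^2n/2$. For large $n$ each row in this set has at least $\delta^2n/4$ neighbours in $J$, so $e(I,J)\ge\gamma n^2$. This proves \eqref{eq:cut}.

By the max-flow min-cut theorem, \eqref{eq:cut} implies that there is a doubly stochastic matrix $(d_{ij})$, supported on neighbouring pairs, with $d_{ij}\le1/(\gamma n)$. Then $s_{ij}\ge\delta\gamma nd_{ij}$. By the theorem of Egorychev and Falikman \cite{Eg,Fa}, a doubly stochastic matrix has permanent at least $n!/n^n$. Hence $\per S\ge(\delta\gamma)^nn!$.

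For the fourth moment we use a cycle expansion, as in \cite{FJ}. Expand $(\det A)^4$ over quadruples of permutations. A quadruple has a nonzero mean only if it uses every entry $0$, $2$ or $4$ times. Halving the multiplicities then gives a $2$-regular bipartite multigraph, which is a disjoint union of double edges and longer cycles. On a longer cycle each edge is used by two of the four permutations, and adjacent edges by complementary pairs, which leaves $6$ possibilities. A double edge contributes at most $\mu s_{ij}^2$. On the other hand, the same multigraph is the union of an ordered pair of permutations in $2$ ways for each longer cycle. As $\mu\ge3$, we obtain
\[
 \E(\det A)^4\le\sum_{\pi,\sigma}w(\pi)w(\sigma)\mu^{\cyc(\pi^{-1}\sigma)},\qquad w(\pi)=\prod_is_{i\pi(i)},
\]
where $\cyc$ is the number of cycles, including fixed points.

Let $p>1$ and $t=\lceil\mu^p\rceil$. We have $w\le1$ and $\sum_\sigma t^{\cyc(\sigma)}=t(t+1)\cdots(t+n-1)\le n!(n+1)^t$. H\"older's inequality in the sum over $\sigma$ thus gives
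\[
 \frac{\E(\det A)^4}{(\per S)^2}\le\Big(\frac{n!(n+1)^t}{\per S}\Big)^{1/p}\le(\delta\gamma)^{-n/p}(n+1)^{t/p}.
\]
Choose $p$ such that $(\delta\gamma)^{-1/p}\le e^{\theta/2}$, and then $n$ large.
\end{proof}

\end{document}
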